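# The Meissner effect in the Hartree theory of anyons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hartree energy of planar fermions carrying a magnetic flux $2\pi\alpha$ each, with a contact repulsion of arbitrary strength $g>0$, coupled to a dynamical magnetic field. For $\alpha=1/n$ we prove the Meissner effect predicted by the theory of anyon superconductivity: every sufficiently weak applied field is expelled from a large sample. The minimization is over all fermionic density matrices and all fields, with no symmetry or smallness assumption. We give two-sided bounds for the critical field, which become sharp at strong coupling. The same analysis shows that the energy has a corner at each Jain filling fraction. Both results follow from a lower bound for the magnetic kinetic energy that is linear in the mismatch between particle number and total flux.

**Keywords.** Anyons, Aharonov–Bohm fluxes, Chern–Simons–Schrödinger functional, Meissner effect, Landau levels.

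## 1. Introduction

Abelian anyons can be described as planar fermions, each carrying an Aharonov–Bohm solenoid of circulation $\alpha\in\mathbb R$. In the Hartree approximation, the solenoids are replaced by a magnetic field proportional to the particle density. We ask whether the resulting system is a superconductor, in the sense that it expels an applied magnetic field.

For $L>0$, let $Q_L:=(0,L)^2$. A *state* on $Q_L$ is an operator
$$
\gamma=\sum_j\gamma_j|u_j\rangle\langle u_j|,\qquad 0\le\gamma_j\le1,\qquad \sum_j\gamma_j\|\nabla u_j\|_{2}^2<\infty,
$$
with $u_j\in H^1_0(Q_L,\mathbb C)$ orthonormal in $L^2$. Its density $\rho_\gamma:=\sum_j\gamma_j|u_j|^2$ belongs to $L^2(Q_L)$, because $\sqrt{\rho_\gamma}\in H_0^1(Q_L)$. Slater determinants correspond to projections.

For a real field $B\in L^2(Q_L)$, we set
$$
A_B(x):=\frac1{2\pi}\int_{Q_L}\frac{(x-y)^\perp}{|x-y|^2}B(y)\,dy,\qquad
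T(\gamma,B):=\sum_j\gamma_j\int_{Q_L}|(-i\nabla+A_B)u_j|^2dx,
$$
so that $\operatorname{curl}A_B=B$ in $Q_L$. The Hartree energy of $\gamma$ in a physical magnetic field $b\in L^2(Q_L)$ is
$$
\mathcal E(\gamma,b):=T(\gamma,\,2\pi\alpha\rho_\gamma+b)+g\int_{Q_L}\rho_\gamma^2\,dx. \tag{1.1}
$$
The last term is the usual contact coupling of Chern–Simons–Schrödinger theory [8]. In an applied field $h\in\mathbb R$, the field $b$ is itself an unknown, and one minimizes the Gibbs energy
$$
\mathcal G_h(\gamma,b):=\mathcal E(\gamma,b)+\kappa\int_{Q_L}(b-h)^2dx,\qquad\kappa>0. \tag{1.2}
$$

Superconductivity of the anyon gas at $\alpha=1/n$ was proposed by Laughlin [11] and developed by Fetter, Hanna and Laughlin [5] and by Chen, Wilczek, Witten and Halperin [2]. Their starting point is to assume that the density is a constant $\rho$. The particles then fill exactly $n$ Landau levels of their own field. A small uniform field $b$, of either sign, destroys this exact filling at a cost $\rho|b|$ per unit area, so a weak field should be expelled. The same assumption underlies the mean-field description of the fractional quantum Hall states of Jain [9] and López and Fradkin [13].

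In these works, non-uniform states are treated only as small fluctuations. This leaves open whether the uniform state minimizes the Hartree energy, and whether the flux can enter at a lower cost through a non-uniform state. Rigorous results on self-consistent anyon functionals concern other regimes: see [3] for the almost-bosonic gas and [6] for the almost-fermionic limit $\alpha\to0$. For fixed $\alpha$, Levitt, Lundholm and Rougerie [12] studied the functional (1.1) with $g=0$ and $b=0$, numerically and through a heuristic local density approximation.

We prove the Meissner effect for (1.2) for every $n\in\mathbb N=\{1,2,\dots\}$ and all $g,\kappa>0$. Our results concern the Hartree functional at zero temperature, not the many-body Hamiltonian. The repulsion may be arbitrarily weak, but the endpoint $g=0$ is not covered.

The proof has two ingredients.

The first is that no magnetic field lowers the kinetic energy below that of the free Fermi gas, which is an inequality of Berezin–Li–Yau type. For constant fields it is due to Erdős, Loss and Vougalter [4]. For arbitrary fields, Laptev and Weidl [10] obtained the sharp constant for Riesz means of order at least $3/2$. We need order one, and we include a proof. It uses a two-basis estimate in the manner of Nussbaum and Szkoła [14], together with a differentiation formula familiar from the Hermitization of non-normal matrices. A trace-identity proof of the planar inequality without field is given in [17].

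The second is a stability estimate for the number of states below a Landau gap, that is, a quantitative form of Středa's formula [18]. Its error is quadratic in the $L^2$ distance of the field from a constant, and it needs no pointwise assumption on the field. It rests on the Aharonov–Casher index [1] and on approximate ladder relations, which have also been used for perturbed Landau Hamiltonians in [16].

Section 2 contains the statements. In Section 3 we discuss gauge changes, operators on a torus and trial states. Sections 4 and 5 establish the two ingredients, and Section 6 applies them to (1.1) and (1.2).

## 2. Statement of the main results

Throughout, $g>0$, and $\rho>0$ is the mean density. We write
$$
e_0(\rho):=(2\pi+g)\rho^2,\qquad
G_L(h):=\inf\{\mathcal G_h(\gamma,b):\ \operatorname{Tr}\gamma=\rho L^2,\ b\in L^2(Q_L)\}.
$$
A pair $(\gamma,b)$ with $\operatorname{Tr}\gamma=\rho L^2$ is an *almost minimizer* if $\mathcal G_h(\gamma,b)\le G_L(h)+L$.

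**Theorem 2.1.** *Let $\alpha=1/n$ with $n\in\mathbb N$, let $\kappa>0$, and put $\mu:=\min\{g,\kappa\}$. There is a constant $K_n>0$, depending only on $n$, such that the following holds with*
$$
H_*:=\frac{\rho}{2\kappa}\,\frac{\mu}{\mu+4K_n}.
$$

*(i) If $|h|<H_*$, there is $C>0$ such that, for all large $L$,*
$$
-C\le G_L(h)-\big(e_0(\rho)+\kappa h^2\big)L^2\le CL,
$$
*and every almost minimizer satisfies*
$$
\int_{Q_L}b^2\,dx+\int_{Q_L}(\rho_\gamma-\rho)^2dx\le CL. \tag{2.1}
$$

*(ii) If $|h|>\rho/(2\kappa)$, there is $c>0$ such that, for all large $L$, every almost minimizer satisfies $h\int_{Q_L}b\,dx\ge cL^2$.*

By (2.1), the field left in the sample is at most of the order of a boundary effect. The transition to flux penetration takes place between $H_*$ and $\rho/(2\kappa)$. The latter is the value suggested by the uniform approximation, and the ratio of the two bounds tends to $1$ as $g,\kappa\to\infty$.

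Our second result concerns a prescribed constant field $b\in\mathbb R$ and arbitrary $\alpha$. Let
$$
e(\rho,b):=\liminf_{L\to\infty}L^{-2}\inf\{\mathcal E(\gamma,b):\operatorname{Tr}\gamma=\rho L^2\}.
$$

**Theorem 2.2.** *Let $\alpha,b\in\mathbb R$ and $\overline B:=2\pi\alpha\rho+b$.*

*(i) We have $e(\rho,b)\ge e_0(\rho)$. Equality holds if and only if $\overline B=0$ or $2\pi\rho/|\overline B|\in\mathbb N$.*

*(ii) For every $n\in\mathbb N$ there are $c,C>0$, depending only on $n,\alpha,g$, such that, with $\Delta:=\big||\overline B|-2\pi\rho/n\big|$,*
$$
c\rho\Delta-C\Delta^2\le e(\rho,b)-e_0(\rho)\le\rho\Delta+\frac{n}{2\pi}\Delta^2 .
$$

**Remark 2.3.** Let $\alpha=-2p$ with $p\in\mathbb N$, and let $b>0$. Then $2\pi\rho/|\overline B|=n$ exactly at the densities $\rho_*$ given by the Jain fractions
$$
\frac{2\pi\rho_*}{b}=\frac{n}{2pn\pm1}.
$$
Near $\rho_*$ we have $\Delta=2\pi(2p\pm1/n)|\rho-\rho_*|$. Hence $e(\rho,b)-e_0(\rho)$ is bounded above and below by positive multiples of $|\rho-\rho_*|$ there. This corner in the energy means that the Hartree gas is incompressible at every Jain fraction.

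Both theorems are deduced from the following estimates, in which the state and the field are unrelated.

**Theorem 2.4.** *Let $\gamma$ be a state on $Q_L$, let $N:=\operatorname{Tr}\gamma$, and let $B\in L^2(Q_L)$. Then*
$$
T(\gamma,B)\ge 2\pi N^2/L^2. \tag{2.2}
$$
*Moreover, let $n\in\mathbb N$, $\delta\in(0,1]$, $B_0\ge L^{-2}$ and $\rho_0:=nB_0/2\pi$. Then*
$$
\begin{aligned}
T(\gamma,B)-4\pi\rho_0N+2\pi\rho_0^2L^2\ \ge\ &(1-\delta)B_0\Big|N-\frac n{2\pi}\int_{Q_L}B\,dx\Big|\\
&-\frac{C_n}{\delta}\Big(\int_{Q_L}(B-B_0)^2dx+B_0\Big),
\end{aligned} \tag{2.3}
$$
*where $C_n$ depends only on $n$.*

The lower bounds hold in particular for Slater determinants. Proposition 6.1 shows that restricting to Slater determinants does not raise the limiting energies either.

## 3. Preliminaries

### 3.1. Gauge transformations

By Young's inequality, $B\mapsto A_B$ is bounded from $L^2(Q_L)$ to $L^4(Q_L)$. Furthermore,
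$$
\big|T(\gamma,B)^{1/2}-T(\gamma,B')^{1/2}\big|\le\|\rho_\gamma\|_2^{1/2}\|A_B-A_{B'}\|_4 .
$$
Hence $T(\gamma,\cdot)$ is continuous on $L^2(Q_L)$.

Since $Q_L$ is simply connected, two potentials in $L^4(Q_L)$ with the same curl differ by $\nabla\vartheta$ for some $\vartheta\in W^{1,4}(Q_L)$. Conjugation by $e^{i\vartheta}$ maps states to states and preserves the density. We may therefore use any convenient potential of a given field. Complex conjugation changes $B$ into $-B$.

### 3.2. Magnetic operators on a torus

Let $\mathbb T$ be a flat rectangular torus of area $S$, and let $B\in C^\infty(\mathbb T,\mathbb R)$ satisfy
$$
\int_{\mathbb T}B\,dx=2\pi\phi,\qquad\phi\in\mathbb Z.
$$
We fix a smooth potential $A$ of $B$ on $\mathbb R^2$ and impose the corresponding magnetic periodic conditions. Equivalently, we work with sections of a Hermitian line bundle over $\mathbb T$.

For $\xi\in\mathbb R^2$, let $\Pi:=-i\nabla+A+\xi$ and
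$$
H_\xi:=\Pi_1^2+\Pi_2^2,\qquad a_\xi:=\Pi_1-i\Pi_2,
$$
$$
X_\xi:=a_\xi a_\xi^*=H_\xi+B,\qquad Y_\xi:=a_\xi^*a_\xi=H_\xi-B .
$$
The operators $H_\xi,X_\xi,Y_\xi$ are nonnegative and have compact resolvent. Translating $\xi$ by a vector $k$ of the dual lattice conjugates all four operators by $e^{ik\cdot x}$. We denote by $\langle\cdot\rangle$ the average over a period cell in $\xi$, and by $\lambda_j(\cdot)$ the eigenvalues in increasing order, counted with multiplicity.

We use two standard facts.

* **The index formula** (Riemann–Roch; compare [1]): $\dim\ker Y_\xi-\dim\ker X_\xi=\phi$. The nonzero spectra of $X_\xi$ and $Y_\xi$ coincide. Hence, if $\phi\ge1$,
$$
\lambda_j(Y_\xi)=0\quad(j\le\phi),\qquad\lambda_{j+\phi}(Y_\xi)=\lambda_j(X_\xi)\quad(j\ge1). \tag{3.1}
$$
* **The diamagnetic inequality** [7]: the kernel of $e^{-tH_\xi}$ is bounded in modulus by the heat kernel of $\mathbb T$. If both sides of $\mathbb T$ have length at least $1$, this gives $e^{-tH_\xi}(x,x)\le(1+(4\pi t)^{-1/2})^2$. Integrating against $te^{-2t}dt$, we obtain
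$$
\|v(H_\xi+2)^{-1}\|_{\rm HS}\le C_0\|v\|_{L^2(\mathbb T)}, \tag{3.2}
$$
where $C_0$ is an absolute constant.

Finally, suppose that $Q_L$ lies in a fundamental rectangle of $\mathbb T$, and let $\gamma$ be a state on $Q_L$. After a gauge change, we multiply its orbitals by $e^{-i\xi\cdot x}$ and extend them by zero. For **every** $\xi$, this produces an operator $\gamma_\xi$ on $\mathbb T$ such that
$$
0\le\gamma_\xi\le1,\qquad\operatorname{Tr}\gamma_\xi=\operatorname{Tr}\gamma,\qquad\operatorname{Tr}(H_\xi\gamma_\xi)=T(\gamma,B|_{Q_L}). \tag{3.3}
$$

### 3.3. Trial states

For $B\in\mathbb R\setminus\{0\}$, let $\nu:=2\pi\rho/|B|$ and $\theta:=\nu-\lfloor\nu\rfloor$. We define
$$
e_{\rm Lan}(\rho,B):=2\pi\rho^2+\frac{B^2}{2\pi}\theta(1-\theta),\qquad e_{\rm Lan}(\rho,0):=2\pi\rho^2 .
$$
This function is locally Lipschitz. Since $\theta(1-\theta)\le|\nu-n|$ for every $n\in\mathbb N$, we have
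$$
e_{\rm Lan}(\rho,B)-2\pi\rho^2\le\frac{n|B|}{2\pi}\Delta\le\rho\Delta+\frac n{2\pi}\Delta^2,\qquad \Delta=\big||B|-2\pi\rho/n\big|. \tag{3.4}
$$

**Lemma 3.1.** *For every constant $b$ and all large $L$, there is a state with $\operatorname{Tr}\gamma=\rho L^2$ and*
$$
\mathcal E(\gamma,b)=\big(e_{\rm Lan}(\rho,2\pi\alpha\rho+b)+g\rho^2\big)L^2+O(L).
$$

*Proof.* Let $\chi_1\in C_c^\infty(0,L)$ satisfy $0\le\chi_1\le1$, $|\chi_1'|\le2$ and $\chi_1=1$ on $[1,L-1]$. Put $\chi(x):=\chi_1(x_1)\chi_1(x_2)$ and
$$
\rho':=\rho L^2\Big/\!\int\chi^2=\rho+O(L^{-1}),\qquad B':=2\pi\alpha\rho'+b .
$$
Let $\Gamma$ be the operator on $L^2(\mathbb R^2)$ that fills the Landau levels of the field $B'$ up to density $\rho'$, the last level being occupied with a constant weight in $[0,1)$. If $B'=0$, let $\Gamma$ be the free Fermi sea of density $\rho'$.

The levels are $(2k+1)|B'|$, each with density $|B'|/2\pi$. Hence $\Gamma$ has constant energy density $e_{\rm Lan}(\rho',B')$. Its current vanishes by translation and rotation invariance.

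The state $\chi\Gamma\chi$ has density $\rho'\chi^2$ and zero current. By the IMS formula, its kinetic energy in the field $B'$ is
$$
e_{\rm Lan}(\rho',B')\int\chi^2+\rho'\int|\nabla\chi|^2 .
$$
Its self-consistent field is $B'+2\pi\alpha\rho'(\chi^2-1)$. The second summand is the curl of
$$
W(x):=2\pi\alpha\rho'\Big(-\chi_1(x_1)^2\int_{L/2}^{x_2}(\chi_1^2-1),\ \int_{L/2}^{x_1}(\chi_1^2-1)\Big).
$$
The field $W$ is uniformly bounded and vanishes on $[1,L-1]^2$. As the current is zero, adding $W$ to the potential changes the kinetic energy by $\int\rho'\chi^2|W|^2=O(L)$. A gauge change, as in Subsection 3.1, gives the required state. ∎

## 4. An averaged bound for Riesz means

In this section we prove the following estimate, in the setting of Subsection 3.2.

**Proposition 4.1.** *For every $\Lambda\ge0$,*
$$
\big\langle\operatorname{Tr}(\Lambda-H_\xi)_+\big\rangle\le\frac{S\Lambda^2}{8\pi}.
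$$

Let $\{u_k\}$ and $\{v_l\}$ be orthonormal eigenbases of $X_\xi$ and $Y_\xi$, with eigenvalues $x_k$ and $y_l$. Let $\sigma_{x,y}$ be the uniform probability measure on the segment with endpoints $x,y$, with $\sigma_{x,x}$ the Dirac mass. We define
$$
w_{kl}:=|\langle u_k,v_l\rangle|^2,\qquad\omega_\xi:=\sum_{k,l}w_{kl}\,\sigma_{x_k,y_l}.
$$
The measure $\omega_\xi$ does not depend on the choice of the bases. Since $\sum_kw_{kl}=\sum_lw_{kl}=1$, its mass on $[0,\Lambda]$ is at most the number of eigenvalues of $X_\xi$ and $Y_\xi$ in that interval. In particular, $\langle\omega_\xi\rangle$ is a locally finite measure on $[0,\infty)$.

**Lemma 4.2.** *There is $c\in[0,S/4\pi]$ such that $\langle\omega_\xi\rangle=c\,dt$ on $[0,\infty)$.*

*Proof.* Let $F\in C_c^\infty(\mathbb R)$, and denote its divided difference by $F[x,y]$. The operators $X_\xi$ form an analytic elliptic family with fixed domain. Hence $F(X_\xi)$ is a smoothing operator depending smoothly on $\xi$, and
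$$
\Phi(\xi):=\operatorname{Tr}\big(a_\xi^*F(X_\xi)\big)
$$
is smooth and periodic.

With $\partial:=\frac12(\partial_{\xi_1}-i\partial_{\xi_2})$, we have $\partial a_\xi=0$, $\partial a_\xi^*=1$ and $\partial X_\xi=a_\xi$. First-order perturbation theory gives
$$
\langle u_j,\partial(F(X_\xi))u_k\rangle=F[x_j,x_k]\langle u_j,a_\xi u_k\rangle .
$$
Therefore
$$
\partial\Phi=\sum_kF(x_k)+\sum_{j,k}F[x_j,x_k]\,|\langle a_\xi^*u_j,u_k\rangle|^2 .
$$
The double sum converges absolutely, since a term vanishes unless one of its indices lies in a fixed finite set.

We may take for $\{v_l\}$ the vectors $x_j^{-1/2}a_\xi^*u_j$ with $x_j>0$, together with a basis of $\ker Y_\xi$. Then
$$
\partial\Phi=\sum_{k,l}w_{kl}\big(F(x_k)+y_lF[x_k,y_l]\big)=\sum_{k,l}w_{kl}\,(tF)[x_k,y_l]=\int(tF)'\,d\omega_\xi .
$$
By periodicity, the left-hand side has average zero.

Every $f\in C_c^\infty(\mathbb R)$ with $\int_0^\infty f=0$ agrees on $[0,\infty)$ with a function of the form $(tF)'$. Indeed, one takes $F(t)=t^{-1}\int_0^tf$ and cuts it off on the negative axis. Thus $\langle\omega_\xi\rangle$ annihilates all such $f$, and so it equals $c\,dt$ for some $c\ge0$.

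To bound $c$, let $f(t)=(\Lambda-t)_+$. By convexity, $\int f\,d\sigma_{x,y}\le\frac12(f(x)+f(y))$, and hence
$$
c\,\frac{\Lambda^2}2\le\frac12\big\langle\operatorname{Tr}f(X_\xi)+\operatorname{Tr}f(Y_\xi)\big\rangle .
$$
Fix $\varepsilon\in(0,1)$. For $\xi$ in a period cell, the forms of $X_\xi$ and $Y_\xi$ are bounded below by $(1-\varepsilon)\int|\nabla u|^2-C_\varepsilon\int|u|^2$ on a fundamental rectangle. By the min-max principle and Weyl's law for the Neumann Laplacian of the rectangle, the right-hand side is at most
$$
\frac{(1+o(1))\,S\Lambda^2}{8\pi(1-\varepsilon)}\qquad\text{as }\Lambda\to\infty .
$$
Letting $\Lambda\to\infty$ and then $\varepsilon\to0$ gives $c\le S/4\pi$. ∎

**Lemma 4.3.** *For every $\xi$ and every $\Lambda\ge0$,*
$$
\operatorname{Tr}(\Lambda-H_\xi)_+\le\int(\Lambda-t)_+\,d\omega_\xi(t).
$$

*Proof.* Let $P$ be the spectral projection of $H_\xi$ on $[0,\Lambda)$. It has finite rank, and its range consists of smooth sections. We set
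$$
p_{kl}:=\langle u_k,Pv_l\rangle,\qquad q_{kl}:=\langle u_k,(1-P)v_l\rangle,
$$
$$
r_{kl}:=(x_k-\Lambda)_++(y_l-\Lambda)_+,\qquad s_{kl}:=(\Lambda-x_k)_++(\Lambda-y_l)_+ .
$$
Expanding in the basis $\{u_k\}$, we find
$$
\operatorname{Tr}P(X_\xi-\Lambda)=\sum_k\Big((x_k-\Lambda)_+\|Pu_k\|^2+(\Lambda-x_k)_+\big(\|(1-P)u_k\|^2-1\big)\Big).
$$
The analogous formula holds for $Y_\xi$ in the basis $\{v_l\}$. We add the two formulas, using $X_\xi+Y_\xi=2H_\xi$ and Parseval's identity, to get
$$
-2\operatorname{Tr}(\Lambda-H_\xi)_+=\sum_{k,l}\big(r_{kl}|p_{kl}|^2+s_{kl}|q_{kl}|^2-s_{kl}w_{kl}\big).
$$
Now $|p_{kl}+q_{kl}|^2=w_{kl}$, and the Cauchy–Schwarz inequality gives $r|p|^2+s|q|^2\ge\frac{rs}{r+s}|p+q|^2$. It follows that
$$
2\operatorname{Tr}(\Lambda-H_\xi)_+\le\sum_{k,l}w_{kl}\frac{s_{kl}^2}{r_{kl}+s_{kl}},
$$
with the convention $0/0=0$. Finally,
$$
\frac{s_{kl}^2}{r_{kl}+s_{kl}}=2\int(\Lambda-t)_+\,d\sigma_{x_k,y_l}(t).
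$$
This is checked directly in the three cases in which both, one or neither of $x_k,y_l$ lie below $\Lambda$. ∎

Proposition 4.1 follows by averaging Lemma 4.3 over $\xi$ and applying Lemma 4.2.

## 5. Stability of the Landau gaps

In this section both sides of $\mathbb T$ have length at least $1$, and $\beta:=B-1$. We write $\lambda_j:=\lambda_j(H_\xi)$. The letter $C_n$ denotes constants depending only on $n$.

If $B\equiv1$, exactly $n\phi$ eigenvalues lie below the gap $(2n-1,2n+1)$. We show that this remains true for every field, up to errors that are square summable.

**Lemma 5.1.** *Let $\phi\ge1$ and $n\in\mathbb N$. Define*
$$
\eta_j:=\begin{cases}\min\{1,(\lambda_j-2n+1)_+\},&j\le n\phi,\\ (2n+1-\lambda_j)_+,&j>n\phi.\end{cases}
$$
*Then $\sum_j\eta_j^2\le C_n\|\beta\|_2^2$ for every $\xi$.*

*Proof.* Consider the operators
$$
H^-:=H_\xi-\beta=Y_\xi+1\ge1,\qquad H^+:=H_\xi+\beta=X_\xi-1\ge-1,
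$$
with eigenvalues $\lambda_j^\pm$. By (3.1),
$$
\lambda_j^-=1\quad(j\le\phi),\qquad\lambda^-_{j+\phi}=\lambda_j^++2\quad(j\ge1). \tag{5.1}
$$

**Step 1: comparison of eigenvalues.** Let $R:=(H_\xi+2)^{-1}$ and $R^\pm:=(H^\pm+2)^{-1}$. These are positive Hilbert–Schmidt operators of norm at most $1$, and $R^\pm-R=\mp R^\pm\beta R$.

We use the Hoffman–Wielandt inequality, which here follows by expanding $\|R^\pm-R\|_{\rm HS}^2$ and applying von Neumann's trace inequality [15] to $\operatorname{Tr}(R^\pm R)$. Together with (3.2), it yields
$$
\sum_j\Big|\frac1{\lambda_j^\pm+2}-\frac1{\lambda_j+2}\Big|^2\le\|R^\pm-R\|_{\rm HS}^2\le C_0^2\|\beta\|_2^2 .
$$
Let
$$
\varepsilon_j^\pm:=\big|\min\{\lambda_j^\pm,2n+1\}-\min\{\lambda_j,2n+1\}\big| .
$$
It follows that
$$
\|\varepsilon^\pm\|_{\ell^2}\le\varepsilon:=(2n+3)^2C_0\|\beta\|_2 .
$$
If $f$ is $1$-Lipschitz and constant on $[2n+1,\infty)$, then $|f(\lambda_j^\pm)-f(\lambda_j)|\le\varepsilon_j^\pm$. All the functions used below have these two properties.

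**Step 2: eigenvalues above the gap.** For $0\le k\le n$ and $j\ge1$, put
$$
d_j^{(k)}:=(2k+1-\lambda_{j+k\phi})_+ .
$$
Since $\lambda_j^-\ge1$, we have $d^{(0)}_j\le\varepsilon_j^-$. For $k<n$, (5.1) gives
$$
\begin{aligned}
d_j^{(k+1)}&\le(2k+3-\lambda^-_{j+(k+1)\phi})_++\varepsilon^-_{j+(k+1)\phi}\\
&=(2k+1-\lambda^+_{j+k\phi})_++\varepsilon^-_{j+(k+1)\phi}\\
&\le d_j^{(k)}+\varepsilon^+_{j+k\phi}+\varepsilon^-_{j+(k+1)\phi}.
\end{aligned}
$$
Hence $\|d^{(n)}\|_{\ell^2}\le(2n+1)\varepsilon$.

**Step 3: eigenvalues below the gap.** For $1\le k\le n$, let $f_k(t):=\min\{1,(t-2k+1)_+\}$, and put $z_j^{(k)}:=f_k(\lambda_j)$ for $j\le k\phi$.

If $j\le\phi$, then $f_k(\lambda_j^-)=0$, so $z_j^{(k)}\le\varepsilon_j^-$. If $k\ge2$ and $\phi<j\le k\phi$, then $f_k(\lambda_j^-)=f_{k-1}(\lambda^+_{j-\phi})$, so
$$
z_j^{(k)}\le z_{j-\phi}^{(k-1)}+\varepsilon^+_{j-\phi}+\varepsilon_j^- .
$$
Hence $\|z^{(n)}\|_{\ell^2}\le(2n-1)\varepsilon$.

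The sequence $\eta$ is the concatenation of $z^{(n)}$ and $d^{(n)}$, which proves the lemma. ∎

**Proposition 5.2.** *Suppose that $Q_L$ lies in a fundamental rectangle of $\mathbb T$. Let $\gamma$ be a state on $Q_L$ with trace $N$, and let $T:=T(\gamma,B|_{Q_L})$. For every $n\in\mathbb N$ and $\delta\in(0,1]$,*
$$
T-2nN+\frac{n^2S}{2\pi}\ge(1-\delta)|N-n\phi|-\frac{C_n}\delta\|\beta\|_2^2 . \tag{5.2}
$$

*Proof.* Assume first that $\phi\ge1$. Fix $\xi$, and let $o_j\in[0,1]$ be the diagonal entries of $\gamma_\xi$ in an eigenbasis of $H_\xi$. By (3.3),
$$
T-2nN+\operatorname{Tr}(2n-H_\xi)_+=\sum_j\big(o_j(\lambda_j-2n)_++(1-o_j)(2n-\lambda_j)_+\big). \tag{5.3}
$$
Set $\tau_j:=1-o_j$ for $j\le n\phi$, and $\tau_j:=o_j$ for $j>n\phi$. Then $0\le\tau_j\le1$ and $\sum_j\tau_j\ge|N-n\phi|$.

For $j\le n\phi$ we have $(2n-\lambda_j)_+\ge1-\eta_j$, and for $j>n\phi$ we have $(\lambda_j-2n)_+\ge1-\eta_j$. Since $\eta_j\le\delta+\eta_j^2/(4\delta)$, the right-hand side of (5.3) is at least
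$$
\sum_j\tau_j(1-\eta_j)\ge(1-\delta)|N-n\phi|-\frac1{4\delta}\sum_j\eta_j^2 .
$$
We apply Lemma 5.1, average over $\xi$, and use Proposition 4.1 with $\Lambda=2n$. This gives (5.2).

Assume now that $\phi\le0$. The Cauchy–Schwarz inequality gives
$$
\|\beta\|_2^2\ge(S+2\pi|\phi|)^2/S\ge S+4\pi|\phi| .
$$
By (3.3) and Proposition 4.1,
$$
T\ge\Lambda N-\frac{S\Lambda^2}{8\pi}\qquad\text{for all }\Lambda\ge0. \tag{5.4}
$$
Taking $\Lambda=2n+1$, we see that the left-hand side of (5.2) is at least
$$
N-C_nS=|N-n\phi|-n|\phi|-C_nS .
$$
The last two terms are bounded by a multiple of $\|\beta\|_2^2$ depending only on $n$, and (5.2) follows. ∎

*Proof of Theorem 2.4.* We use tori with sides $L+t$ and $L$, obtained by adding a strip of width $t$ to $Q_L$.

To prove (2.2), we may assume by Subsection 3.1 that $B\in C_c^\infty(Q_L)$. For $t>0$, we add a smooth field supported in the strip, so that the total flux lies in $2\pi\mathbb Z$. Inequality (5.4) holds on every such torus, whatever its size and flux. Choosing $\Lambda=4\pi N/S$ gives $T(\gamma,B)\ge2\pi N^2/S$, and we let $t\to0$.

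To prove (2.3), we rescale lengths so that $B_0=1$ and $L\ge1$. By density, we may assume that $B-1\in C_c^\infty(Q_L)$. We extend $B$ by the value $1$ in the strip, and choose $t\in[0,2\pi/L)$ so that
$$
\int_{Q_L}B\,dx+tL=2\pi\phi\in2\pi\mathbb Z .
$$
Then
$$
0\le S-L^2<2\pi,\qquad\Big|n\phi-\frac n{2\pi}\int_{Q_L}B\,dx\Big|<n,\qquad\|\beta\|_2^2=\int_{Q_L}(B-1)^2dx .
$$
Since $4\pi\rho_0=2n$ and $2\pi\rho_0^2=n^2/2\pi$, inequality (2.3) follows from (5.2). ∎

## 6. The self-consistent problem

For a state with $\operatorname{Tr}\gamma=\rho L^2$ and a field $b\in L^2(Q_L)$, we set
$$
D:=T(\gamma,2\pi\alpha\rho_\gamma+b)-2\pi\rho^2L^2,\qquad U:=\int_{Q_L}(\rho_\gamma-\rho)^2dx,\qquad V:=\int_{Q_L}b^2dx .
$$
By (2.2), $D\ge0$. Moreover,
$$
\mathcal E(\gamma,b)-e_0(\rho)L^2=D+gU. \tag{6.1}
$$

### 6.1. Expulsion of the field

*Proof of Theorem 2.1.* By (6.1),
$$
\mathcal G_h(\gamma,b)-\big(e_0(\rho)+\kappa h^2\big)L^2=D+gU+\kappa V-2\kappa h\int_{Q_L}b\,dx. \tag{6.2}
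$$
For large $L$, we apply (2.3) with $B_0=2\pi\rho/n$ and $B=\frac{2\pi}n\rho_\gamma+b$. Then $\rho_0=\rho$, so the left-hand side of (2.3) equals $D$. Furthermore,
$$
B-B_0=\frac{2\pi}n(\rho_\gamma-\rho)+b,\qquad B_0\Big|\operatorname{Tr}\gamma-\frac n{2\pi}\int_{Q_L}B\,dx\Big|=\rho\Big|\int_{Q_L}b\,dx\Big| .
$$
The second identity is where the relation $\alpha=1/n$ enters: the particle number cancels the statistical flux exactly. With $K_n:=8\pi^2C_n$, we obtain
$$
D\ge(1-\delta)\rho\Big|\int_{Q_L}b\,dx\Big|-\frac{K_n}\delta(U+V+\rho). \tag{6.3}
$$

If $\mu\ge2K_n$, we choose $\delta=K_n/\mu$ and $\tau=1$. Otherwise, we choose $\delta=1/2$ and $\tau=\mu/(2K_n)$. In both cases,
$$
0<\tau\le1,\qquad\frac{\tau K_n}\delta=\mu,\qquad\tau(1-\delta)\ge\frac\mu{\mu+4K_n}.
$$
Since $D\ge0$, we have $D\ge\tau D$. Hence (6.3) yields
$$
D+gU+\kappa V\ge2\kappa H_*\Big|\int_{Q_L}b\,dx\Big|-\mu\rho. \tag{6.4}
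$$

(i) Let $|h|<H_*$. Combining (6.2) and (6.4), we get
$$
\mathcal G_h(\gamma,b)-\big(e_0(\rho)+\kappa h^2\big)L^2\ge\Big(1-\frac{|h|}{H_*}\Big)(D+gU+\kappa V)-\mu\rho. \tag{6.5}
$$
On the other hand, $e_{\rm Lan}(\rho,2\pi\rho/n)=2\pi\rho^2$. Thus Lemma 3.1, with $b=0$, gives
$$
G_L(h)\le\big(e_0(\rho)+\kappa h^2\big)L^2+CL .
$$
Together with (6.5), this proves the energy bounds and (2.1).

(ii) Let $2\kappa|h|>\rho$, and let $b$ be a small nonzero constant with the sign of $h$. By Lemma 3.1 and (3.4),
$$
\limsup_{L\to\infty}\frac{G_L(h)}{L^2}-e_0(\rho)-\kappa h^2\le(\rho-2\kappa|h|)|b|+\Big(\kappa+\frac n{2\pi}\Big)b^2<0 .
$$
In (6.2), the terms $D$, $gU$ and $\kappa V$ are nonnegative. Therefore, for large $L$, every almost minimizer satisfies $h\int_{Q_L}b\,dx\ge cL^2$ with some fixed $c>0$. ∎

### 6.2. Prescribed uniform fields

*Proof of Theorem 2.2.* Complex conjugation changes $(\alpha,b)$ into $(-\alpha,-b)$, so we may assume $\overline B\ge0$. The total field is
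$$
B=\overline B+2\pi\alpha(\rho_\gamma-\rho).
$$
Its mean value is $\overline B$, and for every constant $B_0$,
$$
\int_{Q_L}(B-B_0)^2dx=4\pi^2\alpha^2U+(\overline B-B_0)^2L^2. \tag{6.6}
$$

(i) The inequality $e\ge e_0$ follows from (6.1). If $\overline B=0$ or $2\pi\rho/\overline B\in\mathbb N$, Lemma 3.1 gives equality.

Conversely, suppose that $e(\rho,b)=e_0(\rho)$ and $\overline B>0$. By (6.1), there is a sequence of states, with $L\to\infty$, such that $D+U=o(L^2)$. Put $\nu:=2\pi\rho/\overline B$, and apply (2.3) with $n=\lceil\nu\rceil$ and $B_0=\overline B$. Its left-hand side equals $D+2\pi(\rho-\rho_0)^2L^2$.

We divide by $L^2$, use (6.6), and let first $L\to\infty$ and then $\delta\to0$. This gives
$$
2\pi(\rho-\rho_0)^2\ge\overline B\,|\rho-\rho_0|,
$$
that is, $(n-\nu)^2\ge n-\nu$. Since $0\le n-\nu<1$, we conclude that $\nu=n$.

(ii) The upper bound follows from Lemma 3.1 and (3.4). For the lower bound, we apply (2.3) with $B_0=2\pi\rho/n$ and $\delta=1/2$. By (6.6),
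$$
D\ge\tfrac12\rho\Delta L^2-2C_n\big(4\pi^2\alpha^2U+\Delta^2L^2+B_0\big).
$$
Choose $\tau\in(0,1]$ with $8\pi^2\alpha^2C_n\tau\le g$. Then
$$
D+gU\ge\tau D+gU\ge\tfrac\tau2\rho\Delta L^2-2\tau C_n(\Delta^2L^2+B_0).
$$
Dividing by $L^2$ and recalling (6.1) completes the proof. ∎

### 6.3. Slater determinants

The trial states of Lemma 3.1 are not projections. The following construction replaces them by Slater determinants in a larger square.

**Proposition 6.1.** *Let $\gamma$ be a state on $Q_\ell$, let $b\in L^2(Q_\ell)$, and extend $b$ periodically. There are finite rank projections $P_k$, which are states on $Q_{k\ell}$, such that, as $k\to\infty$,*
$$
k^{-2}\operatorname{Tr}P_k\to\operatorname{Tr}\gamma,\qquad k^{-2}\mathcal E(P_k,b)\to\mathcal E(\gamma,b).
$$

*Proof.* We round each eigenvalue $\gamma_j$ down to a number of the form $m_j/k^2$, with $m_j$ an integer. This gives a finite rank state $\gamma^{(k)}$. By dominated convergence and Subsection 3.1, its trace and its energy converge to those of $\gamma$.

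Tile $Q_{k\ell}$ by $k^2$ copies of $Q_\ell$, labelled by $c=1,\dots,k^2$. Let $B$ be the periodic extension of $2\pi\alpha\rho_{\gamma^{(k)}}+b$. On each copy, $A_B$ is gauge equivalent to the translate of the potential used on $Q_\ell$. Let $u_{j,c}$ be the corresponding gauge transformed translate of $u_j$, extended by zero.

The functions
$$
k^{-1}\sum_{c=1}^{k^2}e^{2\pi irc/k^2}u_{j,c},\qquad 1\le r\le m_j,
$$
are orthonormal. Let $P_k$ be the projection onto their span. The copies are disjoint, so $\rho_{P_k}$ is the periodic extension of $\rho_{\gamma^{(k)}}$. Hence the self-consistent field of $P_k$ is $B$, and
$$
\operatorname{Tr}P_k=k^2\operatorname{Tr}\gamma^{(k)},\qquad\mathcal E(P_k,b)=k^2\mathcal E(\gamma^{(k)},b).\qquad ∎
$$

The Maxwell term in (1.2) is also additive under this construction. By a diagonal argument, the limiting energies in Theorems 2.1 and 2.2 are therefore reached by Slater determinants whose mean density tends to $\rho$. For $|h|<H_*$, inequality (6.5), applied at their own mean density, shows that every such minimizing sequence satisfies $L^{-2}\int_{Q_L}b^2\,dx\to0$.
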